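\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{^{\top}}

\begin{document}

\title{\textbf{Steady-state approximation for networks of many-server queues:\\
A perturbed-network approach}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large service systems consist of several server pools, and customers may visit a
pool more than once. We study open networks of many-server queues with renewal
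arrivals, Markovian routing, and general service times in the Halfin--Whitt
regime. We prove that the scaled stationary distributions converge, and we
identify the limit as the unique sublinear solution of a system of convolution
equations with Gaussian input. Feedback is allowed, and the interarrival and
service times need only have finite variances.

The proof rests on a bound that holds in every regime: the mean number of
waiting customers in the network is at most a constant over $1-\rho$, where
$\rho$ is the largest traffic intensity and the constant does not depend on the
numbers of servers. To obtain it, we compare the network with a perturbed one
whose servers are driven by stationary renewal processes, and control their
superposition simultaneously in space and time. An example shows that no such
bound holds station by station. A half-loaded single server can have an
arbitrarily long queue when it is fed by a many-server pool.
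\end{abstract}

\section{Introduction}
\label{sec:intro}

A patient in a hospital, a request in a data center, and a caller who is
transferred between agent groups all pass through several pools of parallel
servers. Such pools are commonly staffed by the square-root rule, under which
the number of servers exceeds the offered load by a multiple of its square root.
The corresponding asymptotic regime was introduced by \citet{HW81}. Staffing
decisions concern long-run performance, so the object to be approximated is the
stationary distribution.

For one station with general service times, this problem has a long history.
\citet{Reed09} described the limit on finite time intervals by a convolution
equation. Stationary distributions were shown to converge by \citet{JMM04} for
deterministic service times and by \citet{GM08} for lattice distributions with
finite support. \citet{GG13} proved tightness for general distributions, and
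\citet{AR20} proved convergence under smoothness and moment conditions.
\citet{LG25} obtained a bound of order $1/(1-\rho)$ on the mean queue length,
uniform in the number of servers, when service times have $2+\epsilon$ moments.
\citet{Hong25} gave such a bound with a small constant when the mean residual
service time is bounded.

For networks, the steady-state theory concerns single-server stations.
\citet{GZ06} and \citet{BL09} justified the stationary Brownian approximation of
generalized Jackson networks. Later moment and tightness bounds for that model
include those of \citet{GCD24} and \citet{Puh25}. Networks of many-server queues
were treated by \citet{MMR98} in the Markovian case and on finite time
intervals. \citet{LG25} sketch a possible way of extending their bound to
networks. To our knowledge, even tightness has not been established for networks
with general service times in the Halfin--Whitt regime. Single-station results
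cannot be applied to one station after another. The internal flows are not
renewal processes, and with feedback the arrivals at a station depend on its own
past service times.

This paper proves both tightness and convergence for such networks. Our starting
point is the method of \citet{He15}, who studied one overloaded queue with
abandonment. He replaced the queue by a perturbed system whose servers never
idle, so that service completions form a superposition of stationary renewal
processes. He then showed that this superposition is approximately Brownian when
scaled in both space and time. The joint scaling is relevant here because
steady-state estimates depend on fluctuations over periods much longer than a
service time. Our stations are not overloaded, so the perturbed system is no
longer asymptotically equivalent to the original one. It remains an upper bound,
however, and we replace the functional limit theorem by a maximal inequality
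that holds on all space-time scales at once.

Several other ingredients come from earlier work. Servers that never idle go
back to \citet{Bor65} and \citet{IW70}. They were used for network stability by
\citet{CTK94} and for steady-state bounds by \citet{GG13} and \citet{LG25}, the
latter through maximal inequalities for pooled renewal processes. Monotonicity
of networks whose service times and routing decisions are attached to stations
is classical; see \citet{BF94}. Our linear envelopes are an averaged form of
those in the network calculus of \citet{Cruz91}. Our limit equation extends that
of \citet{Reed09}, and we analyze it as the Bellman equation of a stochastic
shortest path problem, in the spirit of \citet{BT91}.

The paper makes three contributions. First, it establishes the steady-state
Halfin--Whitt limit for networks with arbitrary Markovian routing, without
density or lattice assumptions on the service times. Second, it gives a bound in
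the style of \citet{King62} for the whole network, uniform in the numbers of
servers and in the rates. Third, it shows that a many-server station can store a
burst of customers and release it repeatedly, which rules out a corresponding
bound for each station.

Section~\ref{sec:model} introduces the network and its approximation, and
Section~\ref{sec:limits} states the theorems. The example is in
Section~\ref{sec:example}. We prove the bound in Section~\ref{sec:bound} and the
limit theorem in Section~\ref{sec:conv}, and conclude in
Section~\ref{sec:conclusion}. The maximal inequality and the lemmas are proved
in the appendix.

We end with some notation. The letter $C$ denotes an absolute constant that may
change from line to line. We write $x_+=\max(x,0)$, $f(s,t]=f(t)-f(s)$, and
$(F*f)(t)=\int f(t-x)\,F(\dd x)$. For vector functions, maxima and inequalities
are componentwise, and $F*f$ has components $F_j*f_j$. A measurable function $f$
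on $(-\infty,0]$ is \emph{sublinear} if $\sup_{t\le0}\{|f(t)|-\eta|t|\}<\infty$
for every $\eta>0$.

\section{Network model and its approximation}
\label{sec:model}

There are $J$ stations. Station $j$ has $n_j$ servers and an unlimited buffer,
and serves customers in order of arrival without unnecessary idling. Its
external arrivals form a stationary renewal process $E_j$ with rate
$\alpha_j\ge0$ and squared coefficient of variation $c_{a,j}^2$. Its service
times are iid with distribution $F_j$ and mean $1/\mu_j$. After service at $i$,
a customer moves to $j$ with probability $p_{ij}$ and leaves with probability
$p_{i0}=1-\sum_jp_{ij}$. All primitives are independent. Interarrival and
service times are strictly positive, and there is a finite $m$ such that each of
them satisfies $\E S^2\le m(\E S)^2$.

The matrix $P=(p_{ij})$ has spectral radius less than one. Put $G=(I-P)^{-1}$,
so that $G_{ij}$ is the mean number of visits to $j$ by a customer starting at
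$i$, and let
\[
L=\max_i\sum_jG_{ij},\qquad \ell_j=\sum_iG_{ij}.
\]
Thus $L$ is the largest mean route length, $\ell_j\ge1$, and
$\ell-P\tr\ell=\mathbf 1$. The total arrival rates $\lambda=G\tr\alpha$ are
assumed positive. The offered load at $j$ is $z_j=\lambda_j/\mu_j$, and we
assume
\[
\rho=\max_j\rho_j<1,\qquad\text{where }\rho_j=z_j/n_j.
\]
Let $X_j$ be the number of customers at station $j$, $Z_j=X_j\wedge n_j$ the
number in service, and $Q_j=X_j-Z_j$ the number waiting. Whenever we speak of
the \emph{stationary network}, we assume that the Markov process formed by $X$
and the residual times is positive Harris recurrent, and we take its stationary
version on the whole time axis. See \citet{Sig90} for sufficient conditions.

The approximation is driven by two independent centered Gaussian processes on
$(-\infty,0]$, both vanishing at zero. The first, $\hat\Gamma$, represents
arrivals and routing. It is a $J$-dimensional Brownian motion with covariance
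matrix
\begin{equation}
\Sigma_{jl}=\sum_i\alpha_ic_{a,i}^2G_{ij}G_{il}
+\sum_i\lambda_i\Big(\sum_kp_{ik}G_{kj}G_{kl}-(PG)_{ij}(PG)_{il}\Big).
\label{eq:Sigma}
\end{equation}
The second, $\hat B$, represents service. It has independent components with
stationary increments and $\Var\hat B_j(t)=z_j\Var N_j(|t|)$, where $N_j$ is a
stationary renewal process with interrenewal distribution $F_j$. This is the
Gaussian process that \citet{Whitt85} obtained for superposed renewal processes.
By \eqref{eq:var} below, its increments have variance at most proportional to
their length. Kolmogorov's criterion and the Borel--Cantelli lemma therefore
give a version of $\hat W=\hat\Gamma-\hat B$ with continuous, sublinear paths.

Given $\beta\in(0,\infty)^J$, consider the equation
\begin{equation}
\hat V=\hat W-F*\hat W+F*\max\big(P\tr\hat V,\ \hat V-\beta\big)
\quad\text{on }(-\infty,0].
\label{eq:limit}
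\end{equation}
The component $\hat V_j$ approximates the centered number of services that
station $j$ owes, on average, to the customers now in the network. The first
entry of the maximum is active when station $j$ has idle servers, and the second
when it has a queue. The centered customer counts are approximated by
$\hat X=(I-P\tr)\hat V$.

\section{Limit theorems}
\label{sec:limits}

Consider a sequence of networks indexed by $r$, with $P$ and the $F_j$ fixed.
The $r$th network has external arrival processes $E_j(rt)$, so its offered loads
are $rz_j$. Its numbers of servers satisfy
\begin{equation}
\beta_j^r=\frac{n_j^r-rz_j}{\sqrt r}\to\beta_j\in(0,\infty)
\quad\text{as }r\to\infty.
\label{eq:HW}
\end{equation}
For the $r$th stationary network, put $\tilde X^r=(X^r-rz)/\sqrt r$.

\begin{theorem}
\label{thm:limit}
With probability one, equation \eqref{eq:limit} has exactly one sublinear
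solution $\hat V$. Under \eqref{eq:HW}, the finite-dimensional distributions of
$\tilde X^r$ on $(-\infty,0]$ converge to those of $\hat X=(I-P\tr)\hat V$. In
particular,
\[
\frac{Q^r(0)}{\sqrt r}\Rightarrow\big(\hat X(0)-\beta\big)_+
\quad\text{as }r\to\infty.
\]
\end{theorem}

\begin{remark}
The proof constructs $\hat V$ as the increasing limit of iterates of the right
side of \eqref{eq:limit}. This provides a way to simulate the limit from a
sample path of $\hat W$.
\end{remark}

The second theorem concerns a single network and involves no scaling.

\begin{theorem}
\label{thm:bound}
Every stationary network of Section~\ref{sec:model} satisfies
\[
\sum_{j=1}^J\E Q_j(0)\le\frac{CJL^2m}{1-\rho}.
\]
\end{theorem}

\begin{remark}
The numbers of servers and the rates enter only through $\rho$. A collection of
$J$ isolated $\mbox{M}/\mbox{GI}/1$ queues has total mean queue length
$Jm\rho^2/(2(1-\rho))$. Hence, for bounded route lengths, the dependence on $J$,
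$m$, and $\rho\uparrow1$ is optimal.
\end{remark}

Both proofs use the following estimate for superposed renewal processes.

\begin{theorem}
\label{thm:max}
Let $B$ be the sum of $n$ iid stationary renewal processes whose interrenewal
time $S>0$ has mean $1/\mu$ and satisfies $\mu^2\E S^2\le m$. Put
$\Lambda=n\mu$. Then
\[
\E\sup_{t\ge0}\big\{|B(t)-\Lambda t|-\eta\Lambda t\big\}\le\frac{Cm}{\eta}
\quad\text{for }0<\eta\le1.
\]
\end{theorem}

\begin{remark}
With $\gamma=1/(\Lambda\eta^2)$, the inequality reads
\[
\E\sup_{t\ge0}\Big\{\frac{|B(\gamma t)-\Lambda\gamma t|}{\sqrt{\Lambda\gamma}}-t\Big\}\le Cm.
\]
The process inside is the space-time scaled superposition in Theorem~3 of
\citet{He15}, which converges to a Brownian motion as $n,\gamma\to\infty$. The
inequality holds on the whole half-line, for every $n$ and every
$\gamma\ge1/\Lambda$.
\end{remark}

\section{An example and discussion}
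\label{sec:example}

In a Jackson network, $\E Q_j\le1/(1-\rho_j)$ regardless of the other stations.
One might expect Theorem~\ref{thm:bound} to have a similar refinement. It does
not.

\begin{proposition}
\label{prop:example}
For each $n\ge17$, there is a tandem network with $(n_1,n_2,n_3)=(1,n,1)$,
$m\le4$, $\rho_1<1/2$, $\rho_2=1-1/n$, and $\rho_3=1/2$, such that when it
starts empty,
\[
\liminf_{T\to\infty}\frac1T\int_0^T\E Q_3(t)\,\dd t\ge\frac{n}{34000}.
\]
\end{proposition}

\begin{proof}
Let $a=\lfloor n/17\rfloor$, so that $17a\le n<34a$, and let $p=1/(1000a^2)$.
Interarrival times equal one. The $k$th service time at station~1 is
$1/4+12a\iota_k$, where the $\iota_k$ are iid Bernoulli variables with mean $p$.
Service times at stations 2 and 3 equal $n-1$ and $1/2$. The conditions on $m$
and the loads are then satisfied.

Customer $k$ leaves station~1 a time $1/4+x_k$ after arriving, and starts
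service at station~2 a time $1/4+y_k$ after arriving, where $x_k=0$ for $k\le0$
and
\[
x_k=(x_{k-1}-3/4)_++12a\iota_k,\qquad y_k=\max_{u\ge0}(x_{k-un}-u).
\]
Each $x_k$ is stochastically dominated by the stationary version $x$, which
takes values in $\frac34\mathbb Z$. Balancing the drift gives $\PP[x>0]=16ap$,
and Kingman's bound gives $\E x\le144a^2p+12ap$. Thus
$\PP[y_k>0]\le\PP[x>0]+\E x\le172a^2p$.

Fix $k>an$. There are $a^2$ indices $i=k-un-s$ with $0\le u<a$ and
$16a\le s<17a$, all in $(k-an,k]$. Let $x^\circ,y^\circ$ be the sequences
obtained by setting $\iota_i=0$. Let $\mathcal A_i$ be the event that
$\iota_i=1$ and the following three conditions hold:
\begin{itemize}
\item $\iota_l=0$ for every other $l\in(k-an,k]$;
\item $y^\circ_k=0$;
\item $x^\circ_l=0$ for $i\le l\le i+16a$.
\end{itemize}
These conditions do not involve $\iota_i$, and they fail with total probability
at most $(34+172+272)a^2p<1/2$. The events $\mathcal A_i$ are disjoint, so their
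union has probability at least $a^2p/2=1/2000$.

On $\mathcal A_i$, we have $x_i=12a$ and $x_l=x_l^\circ$ outside $[i,i+16a)$. No
index $k-u'n$ lies in that interval, so $y_k=0$, whereas
$y_{k-s}\ge x_i-u\ge11a$. Customer $k$ therefore reaches station~3 by time
$k+n$, and at most $s-11a$ after customer $k-s$. Serving customers
$k-s,\ldots,k-1$ takes time $s/2$, so customer $k$ waits at least
$11a-s/2\ge2a$. Summing over $k$ shows that the time-average queue length is at
least $2a/2000\ge n/34000$.
\end{proof}

A rare long service at station~1 is followed by a burst of departures. The burst
synchronizes many servers at station~2. Because they seldom idle, they repeat it
in each of their next service cycles, for a number of cycles proportional to
$n$. The queue at station~3 then has the order $1/(1-\rho)$ of the bound for the
whole network.

\section{Uniform bound on queue length}
\label{sec:bound}

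We construct the perturbed network in Section~\ref{sec:perturbed} and estimate
it in Section~\ref{sec:envelope}. Both networks start empty. All processes are
set to zero on $(-\infty,0]$ until we pass to the steady state.

\subsection{Perturbed network}
\label{sec:perturbed}

Let $S_{j,k}$ be the length of the $k$th service started at station $j$, and let
$\varphi_{j,k}\in\{0,\ldots,J\}$ be the destination after the $k$th completion
there. Let $A_j$, $K_j$, and $D_j$ count the arrivals, service starts, and
completions at $j$. Then
\begin{equation}
A_j(t)=E_j(t)+\sum_i\#\{k\le D_i(t):\varphi_{i,k}=j\},\qquad
K_j=\min(A_j,D_j+n_j).
\label{eq:AK}
\end{equation}
Put $V=G\tr X$ and $Y=V-Z$. Since $V=X+P\tr V$, we have $Y=P\tr V+Q\ge0$. With
$G_{0j}=0$, define
\[
\xi_j(t)=\sum_i\sum_{k\le D_i(t)}\big(G_{\varphi_{i,k},j}-(PG)_{ij}\big),\qquad
\Gamma_j=\sum_iG_{ij}E_i+\xi_j.
\]
The process $\xi_j$ is a martingale with bounded increments. It is integrable
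because each server's completions are dominated by a renewal count. Thus
$\E\Gamma_j(t)=\lambda_jt$. Comparing jumps and using $PG=G-I$, we obtain
\begin{equation}
V=\Gamma-D,\qquad Y=\Gamma-K,\qquad \Gamma-A=P\tr V.
\label{eq:VY}
\end{equation}
If $b_{j,k}$ is the time of the $k$th service start at $j$, put
\begin{equation}
M_j(t)=\sum_{k:\,b_{j,k}\le t}\big(1_{\{S_{j,k}>t-b_{j,k}\}}-1+F_j(t-b_{j,k})\big).
\label{eq:M}
\end{equation}
Then $M=F*K-D$. Since $b_{j,k}$ is determined before $S_{j,k}$ is used, the
summands are martingale differences in $k$. From \eqref{eq:VY},
\begin{equation}
V=\Gamma-F*\Gamma+F*Y+M.
\label{eq:Veq}
\end{equation}

Let $\varepsilon=1-\rho$ and $\theta_j=(1+\varepsilon)\rho_j<1$. In the
\emph{perturbed network}, a server may start a service only at an
\emph{opportunity}. If a customer is waiting at an opportunity of a server at
$j$, the server starts that customer, using the next unused $S_{j,k}$. Otherwise
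it draws an independent dummy variable with distribution $F_j$. In either case,
if the variable drawn is $S$, the server's next opportunity comes $S/\theta_j$
time units later. A real customer completes service after time $S$, before that
opportunity. The first opportunities are independent, with the equilibrium
distribution of $S/\theta_j$. At any one instant, arrivals and completions are
processed before opportunities.

Each opportunity draws a variable that has distribution $F_j$ and is independent
of the past. Hence the process $B_j$ counting opportunities at $j$ is a sum of
$n_j$ iid stationary renewal processes. It has rate $(1+\varepsilon)\lambda_j$
and satisfies the moment condition of Theorem~\ref{thm:max}.

The two networks share $E_j$, $S_{j,k}$, and $\varphi_{j,k}$. We mark the
processes of the perturbed network with a star. They satisfy the first equation
in \eqref{eq:AK}, equations \eqref{eq:VY}--\eqref{eq:Veq}, and
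$K_j^*\le\min(A_j^*,D_j^*+n_j)$.

\begin{proposition}
\label{prop:compare}
On each sample path, $D^*\le D$. Consequently,
\[
\sum_jX_j\le\sum_jX_j^*\qquad\text{and}\qquad V\le V^*+\xi-\xi^*.
\]
\end{proposition}

\begin{proof}
Suppose $t$ is the first time at which $K_j^*(t)>K_j(t)$ for some $j$. Every
service counted by $D_i^*(t)$ began strictly before $t$. The service with the
same index began no later in the original network and has the same length. Hence
$D^*(t)\le D(t)$, and so $A^*(t)\le A(t)$. Now \eqref{eq:AK} gives
$K^*(t)\le K(t)$, a contradiction. Therefore $K^*\le K$ and $D^*\le D$ at all
times. The number of exits from the network is nondecreasing in $D$, which gives
the first consequence. The second follows from \eqref{eq:VY}.
\end{proof}

The queue at a perturbed station is
$Q_j^*(t)=\sup_{0\le s\le t}\{A_j^*(s,t]-B_j(s,t]\}$. Put
$\check\Gamma_j^*(t)=\Gamma_j^*(t)-\lambda_jt$ and
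$\check B_j(t)=B_j(t)-(1+\varepsilon)\lambda_jt$ for $t\ge0$. By \eqref{eq:VY},
\begin{equation}
Y_j^*(t)=\sup_{0\le s\le t}\big\{(P\tr V^*)_j(s)
+(\check\Gamma_j^*-\check B_j)(s,t]-\varepsilon\lambda_j(t-s)\big\}.
\label{eq:Yeq}
\end{equation}

\subsection{Envelope estimates}
\label{sec:envelope}

Fix $T>0$. For $a>0$ and a process $U$ that vanishes on $(-\infty,0]$ and has
$\E\sup_{[0,T]}|U|<\infty$, define
\begin{align*}
\langle U\rangle_a&=\frac1T\int_0^T\E\sup_{s\le t}\{U(s)-a(t-s)\}\,\dd t,\\
\|U\|_a&=\frac1T\int_0^T\E\sup_{s\le t}\{|U(s,t]|-a(t-s)\}\,\dd t.
\end{align*}
The first quantity measures the level of $U$ and the second its fluctuations.
Both are nonincreasing in $a$. Both are positively homogeneous and subadditive
in the pair $(U,a)$; for example,
$\langle U+U'\rangle_{a+a'}\le\langle U\rangle_a+\langle U'\rangle_{a'}$. The
next lemma describes how they behave under the operations in \eqref{eq:Veq} and
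\eqref{eq:Yeq}.

\begin{lemma}
\label{lem:rules}
\emph{(a)} If $U\ge0$, then $\langle F_j*U\rangle_a\le\langle U\rangle_a$.

\emph{(b)} If $\E U(t)=0$ for all $t$, then $\langle U\rangle_a\le\|U\|_a$ and
$\langle U-F_j*U\rangle_{2a}\le2\|U\|_a$.

\emph{(c)} If $U(t)=\sup_{0\le s\le t}\{U'(s)+N(s,t]-b(t-s)\}$ for $t\ge0$ and
$a'+2d\le a\le b$, then $\langle U\rangle_a\le\langle U'\rangle_{a'}+2\|N\|_d$.
\end{lemma}

Every source of randomness has fluctuations of Brownian order. Only marginal
estimates are needed, so the dependence created by feedback causes no
difficulty.

\begin{lemma}
\label{lem:noise}
For $0<\eta\le1$ and $U\in\{\xi_j,\xi_j^*,\check\Gamma_j^*,\check B_j,M_j^*\}$,
we have $\|U\|_{\eta\lambda_j}\le Cm\ell_j/\eta$.
\end{lemma}

We now follow the envelopes backward along the routes, giving up part of the
slope at each step.

\begin{proposition}
\label{prop:envelope}
In the stationary network,
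\begin{equation}
\sum_j\E X_j(0)\le\sum_jz_j+\frac{CJL^2m}{1-\rho}.
\label{eq:total}
\end{equation}
Moreover, there is a constant $C_P$, depending only on $P$, such that
\begin{equation}
\E\sup_{s\le0}\{V_j(s)-\eta\lambda_j|s|\}\le(G\tr z)_j+\frac{C_Pm}{\eta}
\quad\text{for }0<\eta\le1-\rho.
\label{eq:envelope}
\end{equation}
\end{proposition}

\begin{proof}
Let $x_j(\eta)=\langle V_j^*\rangle_{\eta\lambda_j}$. Take
$0<\eta'<\eta\le\varepsilon$ and $d=(\eta-\eta')/5$. We have
$\Gamma_j^*-F_j*\Gamma_j^*\le z_j+\check\Gamma_j^*-F_j*\check\Gamma_j^*$. By
\eqref{eq:Veq} and Lemma~\ref{lem:rules}(a),(b),
\[
x_j(\eta)\le z_j+2\|\check\Gamma_j^*\|_{d\lambda_j}+\|M_j^*\|_{d\lambda_j}
+\langle Y_j^*\rangle_{(\eta-3d)\lambda_j}.
\]
By \eqref{eq:Yeq} and Lemma~\ref{lem:rules}(c),
\[
\langle Y_j^*\rangle_{(\eta-3d)\lambda_j}\le
\langle(P\tr V^*)_j\rangle_{\eta'\lambda_j}
+2\|\check\Gamma_j^*-\check B_j\|_{d\lambda_j}.
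\]
Since $\sum_ip_{ij}\lambda_i\le\lambda_j$, the first term on the right is at
most $\sum_ip_{ij}x_i(\eta')$. Lemma~\ref{lem:noise} then yields
\begin{equation}
x(\eta)\le z+\frac{Cm}{\eta-\eta'}\,\ell+P\tr x(\eta').
\label{eq:recursion}
\end{equation}
For fixed $T$, $x(\eta')$ is bounded uniformly in $\eta'$, because
$V_j^*\le L\sum_iE_i(T)$ on $[0,T]$. We may therefore iterate
\eqref{eq:recursion} along $\eta_k=\eta L/(L+k)$ to obtain
\begin{equation}
x(\eta)\le G\tr z+\frac{Cm}{\eta L}\sum_{k\ge0}(L+k)(L+k+1)(P\tr)^k\ell.
\label{eq:series}
\end{equation}
The series converges and does not depend on $T$.

Let $\tau_i$ be the number of services received by a customer who starts at $i$.
Then $\E\tau_i\le L$, and the Markov property gives $\E\tau_i^2\le2L^2$. We have
$\sum_jX_j^*=\sum_jp_{j0}V_j^*$ and
$\sum_j(P^k)_{ij}p_{j0}=\PP[\tau_i=k+1]$. Multiply the $j$th component of
\eqref{eq:series} by $p_{j0}$, sum over $j$, and take $\eta=\varepsilon$. By
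Proposition~\ref{prop:compare} and $\sum_i\ell_i\le JL$,
\[
\frac1T\int_0^T\sum_j\E X_j(t)\,\dd t
\le\sum_iz_i+\frac{Cm}{\varepsilon L}\sum_i\ell_i\,\E(L+\tau_i)^2
\le\sum_iz_i+\frac{CJL^2m}{\varepsilon}.
\]
Proposition~\ref{prop:compare}, Lemmas~\ref{lem:rules}(b) and~\ref{lem:noise},
and \eqref{eq:series} also give
\[
\langle V_j\rangle_{\eta\lambda_j}\le x_j(\eta/2)
+\|\xi_j\|_{\eta\lambda_j/4}+\|\xi_j^*\|_{\eta\lambda_j/4}
\le(G\tr z)_j+\frac{C_Pm}{\eta}.
\]
By positive Harris recurrence, time averages of bounded functionals of the path
over a finite window converge to their stationary means. Our functionals are
nonnegative. Truncate them in size and in window length, let $T\to\infty$, and
remove the truncations by monotone convergence. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
In the stationary network, the first two identities in \eqref{eq:VY} hold for
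increments, and $V$ and $Y$ are integrable by \eqref{eq:total}. Hence $K_j$ and
$D_j$ have intensity $\lambda_j$. Little's law gives $\E Z_j(0)=z_j$. Subtracting
these means from \eqref{eq:total} completes the proof.
\end{proof}

\section{Limit of the stationary network}
\label{sec:conv}

To prove Theorem~\ref{thm:limit}, we first show that each stationary network
satisfies an exact analog of \eqref{eq:limit}. We then enclose its solution
between two quantities that involve only finitely many iterations of that
equation.

In the $r$th stationary network, define $\Gamma^r$ through its increments, with
$\Gamma^r(0)=0$. Define $M^r$ by \eqref{eq:M}, summing over the infinite past.
Since $K_j^r$ has intensity $r\lambda_j$, the sum converges and
$\E M_j^r(t)^2\le rz_j$. The number in service is
\[
Z_j^r(t)=\int K_j^r(t-x,t]\,F_j(\dd x)+M_j^r(t),
\]
and $K^r(s,t]=\Gamma^r(s,t]-Y^r(s,t]$. Thus \eqref{eq:Veq} remains valid. In
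addition, $Z_j^r=X_j^r\wedge n_j^r$ gives $Y^r=\max(P\tr V^r,V^r-n^r)$. Put
\[
\tilde V^r=\frac{V^r-rG\tr z}{\sqrt r},\quad
\tilde\Gamma^r(t)=\frac{\Gamma^r(t)-r\lambda t}{\sqrt r},\quad
\tilde M^r=\frac{M^r}{\sqrt r},\quad
H^r=\tilde\Gamma^r-F*\tilde\Gamma^r+\tilde M^r.
\]
Then $\tilde X^r=(I-P\tr)\tilde V^r$ and
\begin{equation}
\tilde V^r=\cT_r\tilde V^r,\qquad\text{where }
\cT_rf=H^r+F*\max(P\tr f,\ f-\beta^r).
\label{eq:prelimit}
\end{equation}
Let $\cT$ be the same operator with $\hat H=\hat W-F*\hat W$ and $\beta$ in
place of $H^r$ and $\beta^r$. Equation \eqref{eq:limit} is then
$\hat V=\cT\hat V$.

By \eqref{eq:HW}, $\sqrt r(1-\rho^r)\to\min_j\beta_j/z_j>0$.
Theorem~\ref{thm:bound} gives $\E Q_j^r(0)=O(\sqrt r)$, and
$\E(n_j^r-Z_j^r(0))=\beta_j^r\sqrt r$. Hence
\begin{equation}
\sup_r\E\big(|\tilde X^r(0)|+|\tilde V^r(0)|\big)<\infty.
\label{eq:L1}
\end{equation}

We say that jointly measurable vector processes $U^r$ on $(-\infty,0]$
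\emph{converge regularly} to a jointly measurable process $U$ if their
finite-dimensional distributions converge to those of $U$ and
$\sup_{r,t}\E|U^r(t)|^2/(1+t^2)<\infty$. This weak notion is enough for our
purpose.

\begin{lemma}
\label{lem:closure}
If $U^r$ converges regularly to $U$, then for every $j$, $(U^r,F_j*U^r)$
converges regularly to $(U,F_j*U)$.
\end{lemma}

\begin{lemma}
\label{lem:clt}
Under \eqref{eq:HW}, $H^r$ converges regularly to $\hat H$, and
$\sup_{r,t}\E|H^r(t)|^2<\infty$.
\end{lemma}

Put $\cL f=F*(P\tr f)$ and
\[
f_0^r=\sum_{k\ge0}\cL^kH^r,\qquad f_0=\sum_{k\ge0}\cL^k\hat H.
\]
These solve the equations obtained by always selecting the first entry of the
maximum, which corresponds to having infinitely many servers. The following
proposition shows that iteration of $\cT$ forgets its starting function.

\begin{proposition}
\label{prop:bellman}
Fix a sublinear path of $\hat W$. The functions $\cT^kf_0$ increase to the
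unique sublinear solution $\hat V$ of \eqref{eq:limit}. There are a nonrandom
$\eta_0>0$ and a finite function $\bar V\ge\hat V$ such that, for all $c\ge0$
and $0<\theta\le1$, the function $h(t)=(c+\theta\eta_0|t|/2)\,\ell$ satisfies
\begin{equation}
\limsup_{k\to\infty}\cT^kh\le\hat V+\theta(\bar V-\hat V).
\label{eq:forget}
\end{equation}
\end{proposition}

\begin{proof}
The operator $\cT$ is monotone and convex on functions of at most linear growth.
Since $P\tr\ell\le\ell$, it also satisfies $\cT(f+c\ell)\le\cT f+c\ell$ for
$c\ge0$. If $|f(t)|\le(c+\eta|t|)\mathbf 1$, then
\[
|\cL^kf(t)|\le\big(c+\eta|t|+\eta k/\min\nolimits_j\mu_j\big)(P\tr)^k\mathbf 1,
\]
and $(P\tr)^k$ decays geometrically. Because $\hat H$ is sublinear, it follows
that $f_0$ is well defined and sublinear. It also follows that any $f$ of at
most linear growth with $f\ge\cT f$ satisfies $f\ge f_0$, as one sees by
iterating $f\ge\hat H+\cL f$.

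Choose $\eta_0>0$ with $\eta_0\ell_j/\mu_j\le\beta_j/2$ for all $j$, and let
$\delta=\min_j\beta_j/(2\ell_j)$. Put
$\bar V(t)=\hat W(t)+(c_0+\eta_0|t|)\ell$. As $\ell-P\tr\ell=\mathbf 1$ and
$\hat W$ is sublinear, we can choose $c_0$ so that $P\tr\bar V\le\bar V-\beta$
everywhere. Then
\[
(\cT\bar V)_j=\bar V_j+\eta_0\ell_j/\mu_j-\beta_j\le\bar V_j-\delta\ell_j.
\]
In particular, $f_0\le\bar V$. Also $f_0=\hat H+\cL f_0\le\cT f_0$. Hence
$\cT^kf_0$ increases to a limit $\hat V\le\bar V$, and $\hat V=\cT\hat V$ by
monotone convergence. The upper bound holds for arbitrarily small $\eta_0$, with
a suitable $c_0$, so $\hat V$ is sublinear.

Let $f_\theta=(1-\theta)\hat V+\theta\bar V$. Convexity gives
$\cT f_\theta\le f_\theta-\theta\delta\ell$. Therefore, for $c'\ge0$,
\[
\cT(f_\theta+c'\ell)\le f_\theta+(c'-\theta\delta)_+\ell,
\]
and $\cT^k(f_\theta+c'\ell)\le f_\theta$ once $k\ge c'/(\theta\delta)$. The
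function $f_\theta$ differs from $\theta\eta_0|t|\ell$ by a sublinear function,
so $h\le f_\theta+c'\ell$ for some $c'$. This proves \eqref{eq:forget}.

Finally, let $V'$ be a sublinear solution. Then $V'\ge f_0$, so $V'\ge\hat V$.
For each $\theta$, we have $V'\le h$ for some $c$, so
$V'=\cT^kV'\le\cT^kh$. Letting $k\to\infty$ and then $\theta\to0$ gives
$V'\le\hat V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The first assertion is part of Proposition~\ref{prop:bellman}. For the second,
fix finitely many times $t_i\le0$ and a number $\epsilon>0$. Choose $\theta$ so
small that $\theta(\bar V-\hat V)(t_i)\le\epsilon\mathbf 1$ for all $i$ with
probability at least $1-\epsilon$.

Choose $\eta_1>0$ with $\eta_1<\beta_j/z_j$ and
$\eta_1\lambda_j\le\theta\eta_0\ell_j/2$ for all $j$. For large $r$, inequality
\eqref{eq:envelope} applies to the $r$th network with $\eta=\eta_1/\sqrt r$ and
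gives
\[
\E\sup_{s\le0}\{\tilde V_j^r(s)-\eta_1\lambda_j|s|\}\le C_Pm/\eta_1.
\]
The supremum is at least $\tilde V_j^r(0)$, so by \eqref{eq:L1} its positive
part has bounded mean. We can thus choose $c$ such that, for large $r$,
$\tilde V^r\le h$ on $(-\infty,0]$ with probability at least $1-\epsilon$. On
this event, \eqref{eq:prelimit} gives $\tilde V^r\le\cT_r^kh$ for all $k$.

In the other direction, $\tilde V^r\ge H^r+\cL\tilde V^r$, and
$\cL^k\tilde V^r(t)\to0$ in $L^1$ by stationarity. Hence
$\tilde V^r(t)\ge f_0^r(t)$ almost surely for each $t$. By monotonicity and
Fubini's theorem, $\tilde V^r(t_i)\ge\cT_r^kf_0^r(t_i)$ almost surely.

Regular convergence is preserved by linear combinations and maxima, and by
convolutions according to Lemma~\ref{lem:closure}. By Lemma~\ref{lem:clt}, the
series defining $f_0^r(t)$ converges in $L^2$ uniformly in $r$ and $t$. It
follows that for each fixed $k$,
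\begin{equation}
(\cT_r^kf_0^r,\ \cT_r^kh)\text{ converges regularly to }(\cT^kf_0,\ \cT^kh).
\label{eq:pair}
\end{equation}
By Proposition~\ref{prop:bellman}, for all large $k$ the probability that some
component of $(\cT^kh-\cT^kf_0)(t_i)$ is at least $2\epsilon$, for some $i$, is
less than $2\epsilon$. For such $k$, \eqref{eq:pair} and the portmanteau theorem
give
\[
\limsup_{r\to\infty}\PP\Big[\max_{i,j}
\big|\tilde V_j^r(t_i)-(\cT_r^kf_0^r)_j(t_i)\big|>2\epsilon\Big]\le3\epsilon.
\]
Since $\cT^kf_0\to\hat V$ almost surely and $\epsilon$ is arbitrary,
Theorem~3.2 in \citet{Bill99} shows that
$(\tilde V^r(t_i))_i\Rightarrow(\hat V(t_i))_i$. The theorem follows from
$\tilde X^r=(I-P\tr)\tilde V^r$ and $Q^r/\sqrt r=(\tilde X^r-\beta^r)_+$.
\end{proof}

\section{Conclusion and future work}
\label{sec:conclusion}

We have shown that the stationary distributions of many-server networks with
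general service times converge in the Halfin--Whitt regime. The perturbed
network supplies a linear envelope for the distant past. Given that envelope,
monotonicity and convexity reduce the infinite-horizon problem to a central
limit theorem at finitely many times.

The results have some limitations. The constant in Theorem~\ref{thm:bound} is
not optimized, and we do not know the best dependence on $L$. We have proved
that the scaled mean queue lengths are bounded, but not that they converge.
Finally, the comparison in Proposition~\ref{prop:compare} requires all customers
at a station to have the same service time distribution and routing
probabilities. Multiclass networks will need a different argument.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix}

Section~\ref{app:max} proves Theorem~\ref{thm:max}.
Sections~\ref{app:bound} and~\ref{app:limit} contain the proofs of the lemmas.

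\subsection{Proof of the maximal inequality}
\label{app:max}

We begin with a one-sided version of a standard chaining argument; compare
\citet{Mor76}.

\begin{lemma}
\label{lem:chain}
Let $\zeta$ be a process on $[0,\infty)$ with $\zeta(0)=0$. Suppose that for
some $v,h>0$ and all $u\ge0$,
\[
\E\big(\zeta(u,u+x]\big)_+^4\le v^2x^2\ \text{ for }x\ge h,\qquad
\E\sup_{0\le x\le h}\big(\zeta(u,u+x]\big)_+^4\le v^2h^2.
\]
Then $\E\sup_{u\ge0}\{\zeta(u)-au\}\le Cv/a$ whenever $0<a^2\le v/h$.
\end{lemma}

\begin{proof}
Let $\zeta^*(t)=\sup_{u\le t}\zeta(u)$ and $t=2^kh$. Any interval $(0,u]$ with
$u\le t$ is the union of at most one dyadic interval of each length $2^lh$,
$0\le l\le k$, and an initial part of a cell of length $h$. There are $2^{k-l}$
dyadic intervals of length $2^lh$, so
\[
\big(\E\zeta^*(t)^4\big)^{1/4}\le2^{k/4}(vh)^{1/2}
+\sum_{l=0}^k2^{(k-l)/4}(2^lvh)^{1/2}\le C(vt)^{1/2}.
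\]
Choose $t=2^kh$ in $[v/a^2,2v/a^2]$. Using $(x-y)_+\le x^4/y^3$ for $x\ge0$ and
$y>0$,
\[
\E\sup_{u\ge0}\{\zeta(u)-au\}\le\E\zeta^*(t)
+\sum_{l\ge0}\frac{\E\zeta^*(2^{l+1}t)^4}{(2^lat)^3}\le\frac{Cv}{a}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
We may assume $\mu=1$. Let $N$ be one of the $n$ processes, and let $N^\circ$
count the renewals in $(0,t]$ of the corresponding zero-delayed process. The
inequality of \citet{Lor70} states that $\E N^\circ(t)\le t+m-1$. Since
$\E N(t)(N(t)-1)=2\int_0^t\E N^\circ(s)\,\dd s$, we get
\begin{equation}
\Var N(t)\le2mt.
\label{eq:var}
\end{equation}
In the same way, the $k$th factorial moment of $N(t)$ is at most
$k!\,t(t+m)^{k-1}$. Hence $\E N(t)^4\le Cm^3t$ for $t\le m$. Next,
$\E e^{-sS}\le e^{-s+ms^2/2}$ for $s\ge0$, so Chernoff's bound gives
\[
\PP[N^\circ(t)\ge t+x]\le\exp\Big(-\frac{x^2}{2m(t+x)}\Big)\quad\text{for }x>0.
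\]
As $N$ is stochastically dominated by $1+N^\circ$, this yields
$\E(N(t)-t)_+^4\le Cm^2t^2$ for $t\ge m$. Also, $t-N(t)\le t$. For all $t$, we
therefore have
\[
\E(N(t)-t)_+^4\le C(m^2t^2+m^3t),\qquad \E(t-N(t))_+^4\le2mt^3.
\]
Taylor's formula gives $(x+y)_+^4\le x_+^4+4x_+^3y+12x_+^2y^2+12y_+^4$. By
induction, independent centered variables $\chi_i$ satisfy the one-sided
Rosenthal inequality
$\E(\sum\chi_i)_+^4\le6(\sum\E\chi_i^2)^2+12\sum\E(\chi_i)_+^4$. Consequently,
\begin{align}
\E(B(t)-nt)_+^4&\le C(mnt)^2\quad\text{for }t\ge m/n,\label{eq:up}\\
\E(nt-B(t))_+^4&\le C(mnt)^2\quad\text{for }t\le mn.\label{eq:down}
\end{align}
Apply Lemma~\ref{lem:chain} to $B(t)-nt$ with $h=m/n$, $v=Cmn$, and $a=\eta n$.
Its hypotheses follow from \eqref{eq:up} and the monotonicity of $B$. This
bounds the upward deviations as required.

For the downward deviations, let $R_i$ be the first renewal time of the $i$th
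process, so that $\E R_i\le m/2$. List the subsequent interrenewal intervals of
all $n$ processes in order of their left endpoints. Their lengths
$S_1',S_2',\ldots$ are iid copies of $S$, and
\[
nt\le\sum_i(R_i\wedge t)+\sum_{k\le B(t)}S_k'.
\]
Whenever $B(t)\le nt$, it follows that
\begin{equation}
nt-B(t)-\eta nt\le\Big(\sum_i(R_i\wedge t)-\frac{\eta nt}2\Big)
+\max_{k\ge0}\sum_{l\le k}\Big(S_l'-1-\frac\eta2\Big).
\label{eq:split}
\end{equation}
The maximum has mean at most $m/\eta$, by the bound of \citet{King62} for a
random walk with negative drift. If $\eta n<8$, then $\E\sum_iR_i\le4m/\eta$,
and the proof is complete.

Suppose that $\eta n\ge8$, and put $t_0=8m/\eta\le mn$. Times $t\le t_0$ are
covered by \eqref{eq:down} and Lemma~\ref{lem:chain}, applied to $nt-B(t)$
stopped at $t_0$; this process increases by at most $m$ on a cell of length
$m/n$. For $t\ge t_0$, let $\nu=\#\{i:R_i>t_0\}$. The first term on the right of
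\eqref{eq:split} is at most
\[
\Big(\sum_iR_i1_{\{R_i\le t_0\}}-2mn\Big)_+
+1_{\{\nu>\eta n/4\}}\sum_iR_i1_{\{R_i>t_0\}}.
\]
The first sum has mean at most $mn/2$ and variance at most $t_0mn/2$. By
$(x-y)_+\le x^2/(4y)$, the first term has mean at most $t_0/12$. The second term
has mean at most $(mn/2)\,\PP[\nu'>\eta n/8]$, where $\nu'$ is the count $\nu$
with one index omitted. The mean and variance of $\nu'$ are at most $\eta n/16$,
so Chebyshev's inequality bounds this probability by $16/(\eta n)$. Both terms
thus have mean at most $Cm/\eta$.
\end{proof}

\subsection{Proofs of lemmas for Theorem~\ref{thm:bound}}
\label{app:bound}

\begin{proof}[Proof of Lemma~\ref{lem:rules}]
Write $U^a(t)$ and $\omega_aU(t)$ for the suprema in the definitions of
$\langle U\rangle_a$ and $\|U\|_a$. Both vanish for $t\le0$. Convolution with
$F_j$ does not increase the integral over $[0,T]$ of a nonnegative function that
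vanishes for $t\le0$. Part (a) follows from $(F_j*U)^a\le F_j*U^a$. Part (b)
follows by taking expectations in
\[
U^a\le U+\omega_aU,\qquad
(U-F_j*U)^{2a}\le U-F_j*U+\omega_aU+F_j*\omega_aU.
\]
For (c), let $0\le s\le u\le t$. Then $N(s,u]\le2\omega_dN(t)+2d(t-s)$ and
$b(u-s)+a(t-u)\ge a(t-s)$. Hence $U^a(t)\le(U')^{a'}(t)+2\omega_dN(t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
The law of a stationary renewal process is invariant under time reversal.
Theorem~\ref{thm:max} therefore gives the bound for $\check B_j$. With $n=1$, it
also gives $\|\check E_i\|_{\eta\alpha_i}\le Cm/\eta$ for the centered external
arrival processes $\check E_i$.

Consider $\xi_j$; the argument for $\xi_j^*$ is identical. List the completions
in the network chronologically, breaking ties by station. Let $t_k$ be the time
of the $k$th completion and $\Delta_k$ its contribution to $\xi_j$. Condition on
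all primitives except routing, and reveal the routing decisions one at a time.
Then $t_k$ is predictable, and the $\Delta_k$ are bounded martingale
differences.

Let $R$ start at zero, decrease at rate $a$ while positive, and jump from its
current value $R_k$ to $(R_k+\Delta_k)_+$ at the $k$th completion. Then
$R(t)\ge\sup_{s\le t}\{\xi_j(s,t]-a(t-s)\}$. Tracking $R^2$ gives
\[
2a\int_0^{T\wedge t_{k+1}}R(t)\,\dd t\le
\sum_{l\le k}(2R_l\Delta_l+\Delta_l^2)1_{\{t_l\le T\}}.
\]
Take expectations, let $k\to\infty$, and repeat the argument for $-\xi_j$. We
obtain $\|\xi_j\|_a\le(aT)^{-1}\E\sum_{t_k\le T}\Delta_k^2$. By \eqref{eq:VY},
$\E D_i(T)\le\lambda_iT$. Since $\sum_i\lambda_ip_{il}\le\lambda_l$,
\[
\frac1T\E\sum_{t_k\le T}\Delta_k^2\le
\sum_i\lambda_i\Big(\sum_lp_{il}G_{lj}^2-(G_{ij}-1_{\{i=j\}})^2\Big)
\le2\lambda_jG_{jj}.
\]
Hence $\|\xi_j\|_{\eta\lambda_j}\le2\ell_j/\eta$. Using
$\sum_iG_{ij}\alpha_i=\lambda_j$, we also get
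\[
\|\check\Gamma_j^*\|_{\eta\lambda_j}\le
\sum_{i:\,\alpha_i>0}G_{ij}\|\check E_i\|_{\eta\alpha_i/2}
+\|\xi_j^*\|_{\eta\lambda_j/2}\le\frac{Cm\ell_j}{\eta}.
\]

It remains to treat $M_j^*$. We drop the index $j$ and the star, and put
$\Lambda=(1+\varepsilon)\lambda$. The increment of $M$ over an interval $I$ is
\[
M(I)=\sum_k\big(F(I-b_k)-1_{\{b_k+S_k\in I\}}\big).
\]
The summands are martingale differences bounded by one. Their conditional
variances sum to at most $(F*K)(I)$. Every service starts at an opportunity, so
$(F*K)(I)\le\int B(I-x)\,F(\dd x)$, where $B$ is extended to a stationary
process on $\mathbb R$. Theorem~21.1 in \citet{Burk73} bounds the fourth moment
of a martingale by $C$ times the sum of the second moment of its predictable
variation and the fourth moment of its largest increment. Together with Jensen's
inequality and \eqref{eq:var}, this gives
\[
\E M(I)^4\le C\big(\E B(I)^2+1\big)\le C(\Lambda|I|)^2
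\quad\text{if }\Lambda|I|\ge m.
\]
For every subinterval $I'$ of $I$,
\[
|M(I')|\le\max\{D(I),(F*K)(I)\}\le|M(I)|+(F*K)(I).
\]
When $\Lambda|I|=m$, the right side has fourth moment at most $Cm^4$, by
\eqref{eq:up}. For each $t$, Lemma~\ref{lem:chain} therefore applies to
$\zeta(u)=\pm M(t-u,t]$ with $h=m/\Lambda$, $v=Cm\Lambda$, and $a=\eta\lambda$.
It yields $\|M\|_{\eta\lambda}\le Cm/\eta$.
\end{proof}

\subsection{Proofs of lemmas for Theorem~\ref{thm:limit}}
\label{app:limit}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
The moment bound follows from Jensen's inequality and the finite second moment
of $F_j$. Let $S_1,\ldots,S_k$ be iid with distribution $F_j$, independent of
everything else. Then
\[
\E\Big|(F_j*U^r)(t)-\frac1k\sum_{l\le k}U^r(t-S_l)\Big|^2
\le\frac1k\int\E|U^r(t-x)|^2\,F_j(\dd x).
\]
The right side tends to zero as $k\to\infty$, uniformly in $r$. By Fatou's
lemma, the same is true for $U$. For fixed $k$, conditioning on the $S_l$ shows
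that the averages converge in distribution jointly with any finite collection of
values of $U^r$. Theorem~3.2 in \citet{Bill99} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clt}]
By \eqref{eq:var} and the martingale property of $\xi^r$, the second moment of
$\tilde\Gamma^r(s,t]$ is at most a constant times $t-s$, uniformly in $r$. Also
$\E\tilde M_j^r(t)^2\le z_j$. These bounds give the moment assertion. Together
with \eqref{eq:VY} and \eqref{eq:L1}, they imply that $K_j^r(s,t]/r$ and
$D_j^r(s,t]/r$ converge to $\lambda_j(t-s)$ in $L^1$.

Fix a linear combination of finitely many values of $\tilde M^r$ and of the
increments of $\xi^r/\sqrt r$. Discarding the services that started before a
time $-x_0$ changes it by an amount that vanishes in $L^2$ as $x_0\to\infty$,
uniformly in $r$, because $K_j^r$ has intensity $r\lambda_j$ and $F_j$ has a
finite mean. Let $\mathcal F_0$ be generated by the state at time $-x_0$ and the
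entire external arrival processes. List the later service starts and completions
chronologically, with completions first in case of ties. Reveal a service time
at each start and a routing decision at each completion.

The truncated combination is then a martingale with increments of order
$r^{-1/2}$. Its predictable variation has the form
\[
\frac1r\sum_j\int_{-x_0}^0\phi_j\,\dd K_j^r+\frac1r\sum_j\int_{-x_0}^0\psi_j\,\dd D_j^r,
\]
where $\phi_j$ and $\psi_j$ are deterministic, bounded, and continuous outside a
countable set. It therefore converges in probability to
$\sum_j\lambda_j\int_{-x_0}^0(\phi_j+\psi_j)\,\dd t$. We apply the martingale
central limit theorem \citep[Corollary~3.1]{HH80} under the conditional law
given $\mathcal F_0$. It shows that the combination is asymptotically Gaussian
with this variance and asymptotically independent of the external arrivals.
Those arrivals obey the central limit theorem for renewal processes.

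Each revealed variable contributes either to the routing martingale or to a
single $M_j^r$. Letting $x_0\to\infty$, we conclude that the finite-dimensional
distributions of $(\tilde\Gamma^r,\tilde M^r)$ converge to those of
$(\hat\Gamma,\hat M)$. Here $\hat\Gamma$ has covariance \eqref{eq:Sigma}, and
the $\hat M_j$ are centered Gaussian processes, independent of each other and of
$\hat\Gamma$, with
\begin{equation}
\Cov(\hat M_j(t),\hat M_j(t'))=\lambda_j\int_{-\infty}^{t\wedge t'}
\Cov\big(1_{\{S>t-b\}},1_{\{S>t'-b\}}\big)\,\dd b,\qquad S\sim F_j.
\label{eq:covM}
\end{equation}

To identify $\hat M_j$, form the sum \eqref{eq:M} for one server that is always
busy, so that its service starts are the points of the stationary renewal
process $N_j$. The covariance of this sum is \eqref{eq:covM} with $\mu_j$ in
place of $\lambda_j$. Exactly one service is in progress at any time, so the sum
equals
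\[
1-\int N_j(t-x,t]\,F_j(\dd x)=-(\check N_j-F_j*\check N_j)(t),
\qquad\text{where }\check N_j(t)=N_j(t)-\mu_jt.
\]
Since $\lambda_j=z_j\mu_j$, we may take $\hat M=-(\hat B-F*\hat B)$. By
Lemma~\ref{lem:closure}, $H^r$ converges regularly to
$\hat\Gamma-F*\hat\Gamma+\hat M=\hat H$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem[Aghajani and Ramanan(2020)]{AR20}
Aghajani, R., K. Ramanan. 2020. The limit of stationary distributions of
many-server queues in the Halfin--Whitt regime. \emph{Math. Oper. Res.}
\textbf{45} 1016--1055.

\bibitem[Baccelli and Foss(1994)]{BF94}
Baccelli, F., S. Foss. 1994. Ergodicity of Jackson-type queueing networks.
\emph{Queueing Syst.} \textbf{17} 5--72.

\bibitem[Bertsekas and Tsitsiklis(1991)]{BT91}
Bertsekas, D. P., J. N. Tsitsiklis. 1991. An analysis of stochastic shortest
path problems. \emph{Math. Oper. Res.} \textbf{16} 580--595.

\bibitem[Billingsley(1999)]{Bill99}
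Billingsley, P. 1999. \emph{Convergence of Probability Measures}. 2nd ed. Wiley,
New York.

\bibitem[Borovkov(1965)]{Bor65}
Borovkov, A. A. 1965. Some limit theorems in the theory of mass service, II.
\emph{Theory Probab. Appl.} \textbf{10} 375--400.

\bibitem[Budhiraja and Lee(2009)]{BL09}
Budhiraja, A., C. Lee. 2009. Stationary distribution convergence for generalized
Jackson networks in heavy traffic. \emph{Math. Oper. Res.} \textbf{34} 45--56.

\bibitem[Burkholder(1973)]{Burk73}
Burkholder, D. L. 1973. Distribution function inequalities for martingales.
\emph{Ann. Probab.} \textbf{1} 19--42.

\bibitem[Chang et~al.(1994)]{CTK94}
Chang, C.-S., J. A. Thomas, S.-H. Kiang. 1994. On the stability of open
networks: A unified approach by stochastic dominance. \emph{Queueing Syst.}
\textbf{15} 239--260.

\bibitem[Cruz(1991)]{Cruz91}
Cruz, R. L. 1991. A calculus for network delay, Part I. \emph{IEEE Trans.
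Inform. Theory} \textbf{37} 114--131.

\bibitem[Gamarnik and Goldberg(2013)]{GG13}
Gamarnik, D., D. A. Goldberg. 2013. Steady-state GI/GI/$n$ queue in the
Halfin--Whitt regime. \emph{Ann. Appl. Probab.} \textbf{23} 2382--2419.

\bibitem[Gamarnik and Mom\v{c}ilovi\'c(2008)]{GM08}
Gamarnik, D., P. Mom\v{c}ilovi\'c. 2008. Steady-state analysis of a multiserver
queue in the Halfin--Whitt regime. \emph{Adv. Appl. Probab.} \textbf{40}
548--577.

\bibitem[Gamarnik and Zeevi(2006)]{GZ06}
Gamarnik, D., A. Zeevi. 2006. Validity of heavy traffic steady-state
approximations in generalized Jackson networks. \emph{Ann. Appl. Probab.}
\textbf{16} 56--90.

\bibitem[Guang et~al.(2024)]{GCD24}
Guang, J., X. Chen, J. G. Dai. 2024. Uniform moment bounds for generalized
Jackson networks in multi-scale heavy traffic. arXiv:2401.14647.

\bibitem[Halfin and Whitt(1981)]{HW81}
Halfin, S., W. Whitt. 1981. Heavy-traffic limits for queues with many
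exponential servers. \emph{Oper. Res.} \textbf{29} 567--588.

\bibitem[Hall and Heyde(1980)]{HH80}
Hall, P., C. C. Heyde. 1980. \emph{Martingale Limit Theory and Its Application}.
Academic Press, New York.

\bibitem[He(2015)]{He15}
He, S. 2015. Diffusion approximation for efficiency-driven queues: A space-time
scaling approach. arXiv:1506.06309.

\bibitem[Hong(2025)]{Hong25}
Hong, Y. 2025. An interpretable universal bound for multiserver queues via a
leave-one-out technique. arXiv:2510.11015.

\bibitem[Iglehart and Whitt(1970)]{IW70}
Iglehart, D. L., W. Whitt. 1970. Multiple channel queues in heavy traffic, I.
\emph{Adv. Appl. Probab.} \textbf{2} 150--177.

\bibitem[Jelenkovi\'c et~al.(2004)]{JMM04}
Jelenkovi\'c, P., A. Mandelbaum, P. Mom\v{c}ilovi\'c. 2004. Heavy traffic limits
for queues with many deterministic servers. \emph{Queueing Syst.} \textbf{47}
53--69.

\bibitem[Kingman(1962)]{King62}
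Kingman, J. F. C. 1962. Some inequalities for the queue GI/G/1.
\emph{Biometrika} \textbf{49} 315--324.

\bibitem[Li and Goldberg(2025)]{LG25}
Li, Y., D. A. Goldberg. 2025. Simple and explicit bounds for multiserver queues
with $1/(1-\rho)$ scaling. \emph{Math. Oper. Res.} arXiv:1706.04628.

\bibitem[Lorden(1970)]{Lor70}
Lorden, G. 1970. On excess over the boundary. \emph{Ann. Math. Statist.}
\textbf{41} 520--527.

\bibitem[Mandelbaum et~al.(1998)]{MMR98}
Mandelbaum, A., W. A. Massey, M. I. Reiman. 1998. Strong approximations for
Markovian service networks. \emph{Queueing Syst.} \textbf{30} 149--201.

\bibitem[M\'oricz(1976)]{Mor76}
M\'oricz, F. 1976. Moment inequalities and the strong laws of large numbers.
\emph{Z. Wahrsch. Verw. Gebiete} \textbf{35} 299--314.

\bibitem[Puhalskii(2025)]{Puh25}
Puhalskii, A. 2025. On tightness and exponential tightness in generalised
Jackson networks. arXiv:2511.00873.

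\bibitem[Reed(2009)]{Reed09}
Reed, J. 2009. The G/GI/$N$ queue in the Halfin--Whitt regime. \emph{Ann. Appl.
Probab.} \textbf{19} 2211--2269.

\bibitem[Sigman(1990)]{Sig90}
Sigman, K. 1990. The stability of open queueing networks. \emph{Stochastic
Process. Appl.} \textbf{35} 11--25.

\bibitem[Whitt(1985)]{Whitt85}
Whitt, W. 1985. Queues with superposition arrival processes in heavy traffic.
\emph{Stochastic Process. Appl.} \textbf{21} 81--91.

\end{thebibliography}
\end{document}
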